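\documentclass[reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\p}{\partial}
\newcommand{\ub}{\bar u}
\newcommand{\hx}{\hat x}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\avg}{avg}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}
\title[Scalar-flat toric K\"ahler metrics in all dimensions]
{Complete scalar-flat K\"ahler metrics on non-compact toric manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
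We prove that every strictly unbounded symplectic toric manifold, of any dimension, carries complete scalar-flat K\"ahler toric metrics. Equivalently, such metrics exist in every K\"ahler class on every projective toric resolution of an affine toric variety with a fixed point. No condition on the canonical bundle and no stability condition is needed. In complex dimension $n$ the metrics depend on $(n-2)(n+3)/2$ parameters, have bounded curvature and volume growth of order $n+2$, and are determined by their asymptotics. The case $n=2$ is due to Abreu and Sena-Dias.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to extend to all dimensions the existence theorem for scalar-flat K\"ahler toric metrics proved for $4$-manifolds in \cite{as}. Our main result is the following.

\begin{thm}\label{main}
Every strictly unbounded symplectic toric manifold $X$ of real dimension $2n\geq 4$ admits a family of complete, compatible, scalar-flat K\"ahler toric metrics depending on $(n-2)(n+3)/2$ parameters. Each of them has bounded curvature, and its balls of large radius $R$ about a given point have volume comparable to $R^{n+2}$.
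\end{thm}

Roughly speaking, $X$ is strictly unbounded if its moment polyhedron $P$ has a vertex and contains an open cone. The precise definition, and a more precise form of the theorem, are in section \ref{background}. As complex manifolds these are the projective toric resolutions of affine toric varieties with a fixed point, and the choice of $P$ is the choice of a K\"ahler class. Examples are all iterated toric blow-ups of $\bbC^n$ and all negative line bundles over projective toric manifolds.

In real dimension $4$ the equation can be linearized, and the picture is rather complete. Joyce \cite{j} and Calderbank--Singer \cite{cs} found ALE metrics on resolutions of cyclic singularities, and Donaldson \cite{d2} found generalized Taub-NUT metrics on $\bbR^4$. Abreu and Sena-Dias \cite{as} constructed both types on every strictly unbounded toric $4$-manifold. Their energy is finite \cite{s1}, uniqueness is treated in \cite{s2,we}, and cusps are added in \cite{fe}.

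No such linearization is known for $n\geq 3$. Explicit complete examples come from additional symmetry or from Hamiltonian $2$-forms \cite{si,hs,ar,ac,ci}. General existence results are available for Ricci-flat metrics, either asymptotically conical \cite{vc} or of Taub-NUT type \cite{li,min,ma}, but these need a trivial canonical bundle. Recent work deals with uniqueness in the ALE case \cite{y} and with scalar-flat cones \cite{alp}. We know of no earlier existence theorem for arbitrary $P$ in any dimension $n\geq 3$.

An asymptotically conical solution would require a Sasaki metric of constant scalar curvature at infinity, which is in general an obstructed problem. We avoid it by collapsing $n-2$ directions of the torus. We slice $P$ by the translates of a generic $2$-plane, put the ALE metric of \cite{as} on each slice, and put a flat metric on the space of slices. Fibrations by growing ALE spaces appear, for Calabi--Yau metrics, in \cite{li2,cr,sz}. In our case the fibration is not close to a solution, even at infinity, because the slices change combinatorial type along unbounded walls. So we do not use a gluing argument. We solve a penalized equation and remove the penalty by means of estimates that pass from large scales down to a fixed scale.

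Some of the tools are adapted from elsewhere. The integration by parts formula is Donaldson's \cite{d0,d1}. The maximum principles for the determinant are in the spirit of \cite{tw,d1}. The second order estimate is that of Chen and Cheng \cite{cc}. The passage between scales follows the pattern of Evans' partial regularity theorem \cite{e}.

We do not classify complete scalar-flat toric metrics for $n\geq 3$. It would be interesting to know when the asymptotic parameter $A$ below can have rank different from $n-2$.

Section \ref{background} fixes notation and section \ref{slices} builds an approximate potential from the slices. Section \ref{determinant} contains the pointwise estimates and section \ref{penalized} solves the penalized equation. The estimates at large scales are in section \ref{large}. We prove the theorem in section \ref{proof} and give examples in section \ref{examples}.

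\section{Background}\label{background}

\subsection{Symplectic potentials}
Let
\[
P=\{x\in\bbR^n:\ \ell_a(x)=\ip{\nu_a}{x}-\lambda_a\geq 0,\ a=1,\dots,d\}
\]
be a Delzant polyhedron with $d$ facets and at least one vertex. Let $X$ be the corresponding symplectic toric manifold.

\begin{defn}
$X$ is \emph{strictly unbounded} if there is $e\in\bbR^n$ with $c_a=\ip{\nu_a}{e}>0$ for all $a$.
\end{defn}

We put $\delta=\min_a\ell_a/c_a$, so that $\delta(x+te)=\delta(x)+t$. A \emph{symplectic potential} is a convex function $u$ such that $u-\sum\ell_a\log\ell_a$ is smooth on $P$ and $D^2u$ is comparable to $\sum d\ell_a^2/\ell_a$ on bounded subsets of $P$. It defines the K\"ahler metric $u_{ij}dx_idx_j+u^{ij}d\theta_id\theta_j$ on $X$, where the angles have period $4\pi$ \cite{g,a1,as}. Write $\xi=\nabla u$, let $\varphi(\xi)$ be the Legendre transform of $u$, and put $F=-\log\det D^2u$. On invariant functions the Laplacian and the scalar curvature are
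\begin{equation}\label{abreu}
\Delta=\p_i(u^{ij}\p_j)=\varphi^{ij}\p_{\xi_i}\p_{\xi_j},\qquad S(u)=-(u^{ij})_{ij}=-\Delta F .
\end{equation}
Define $d\sigma$ on the $a$th facet by $dx=d\sigma\, d\ell_a$. Donaldson's formula \cite{d0,d1} is
\begin{equation}\label{parts}
\int_P u^{ij}\psi_{ij}\,dx=\int_{\p P}\psi\,d\sigma-\int_P S(u)\psi\,dx .
\end{equation}
It holds for compactly supported $\psi$ that are $C^2$ functions of $x$ and $u(x)$, since the $\ell\log\ell$ terms produce no additional boundary term.

\begin{defn}
A positive semi-definite quadratic form $A$ on $\bbR^n$ is \emph{admissible} if $E=\ker A$ is a plane containing a vector $e$ as above, and the restrictions $\nu_a|_E$ are pairwise linearly independent.
\end{defn}

No two $\nu_a$ are proportional. So admissible forms are a non-empty open subset of the forms of rank $n-2$, and this set has dimension $(n-2)(n+3)/2$. Fix $A$ and $e$, and write $x=(p,y)\in\bbR^{n-2}\oplus E$ with $A=|dp|^2$. Let $\Pi_p\subset E$ be the slice of $P$ over $p$, and let $v_p$ be the potential of the ALE metric on $\Pi_p$, which is recalled in section \ref{slices}. Put
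\[
u_A=\tfrac12|p|^2+\sum_a\ell_a\log\ell_a,\qquad g_\rho=A+\sum_a\frac{d\ell_a^2}{\ell_a+\rho^2},
\]
so that $g_0=D^2u_A$. We will prove the following.

\begin{thm}\label{precise}
For every admissible $A$ there is a symplectic potential $u$ with $S(u)=0$ such that, for some $C,\gamma>0$,
\begin{equation}\label{asym}
C^{-1}g_0\leq D^2u\leq Cg_0,\qquad |D^2u-A-D^2_yv_p|_{g_0}\leq C\delta^{-\gamma}.
\end{equation}
It is unique up to affine functions. The metric is complete, and its curvature and all covariant derivatives of its curvature are bounded.
\end{thm}

Unless we say otherwise, constants depend only on $P$, $A$, $e$. The sign $\approx$ means comparable up to such constants.

\subsection{Balls}
For $z\in P$ and $\rho\geq1$ let $B(z,\rho)=\{x\in P:|x-z|_{g_\rho(z)}<\rho\}$. On $B(z,K\rho)$ we have $\ell_a+\rho^2\approx\ell_a(z)+\rho^2$, with constants depending on $K$. The balls are convex, increasing in $\rho$ and doubling. They are comparable to the balls of the $g_0$-distance, which is $\approx|p-p'|+\sum|\sqrt{\ell_a}-\sqrt{\ell_a'}|$. The function
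\[
w_{z,\rho}=\Big(1+\rho^{-2}|p-p_z|^2+\rho^{-2}\sum_a\big(\sqrt{\ell_a+\rho^2}-\sqrt{\ell_a(z)+\rho^2}\big)^2\Big)^{1/2}
\]
is proper, and $|D^kw_{z,\rho}|_{g_\rho}\leq C_k\rho^{-k}$ for $k\geq1$. For each $\rho$ we fix a partition of unity $\chi_z$, subordinate to balls $B(z,c\rho)$ with bounded overlap, that obeys the same derivative bounds.

To \emph{normalize at $(z,\rho)$} means to take affine coordinates centred at $z$ in which $\rho^{-2}g_\rho(z)$ is Euclidean, to divide potentials, $\ell_a$ and $\delta$ by $\rho^2$, and to multiply $e$ and $S$ by $\rho^2$. This preserves \eqref{parts}. We then write $B_r=P\cap\{|x|<r\}$. The set $B_1$ contains a ball of definite radius on which $\delta\geq c$. Also $|e|\leq C$, and $x+e+\eta\in P$ whenever $x\in B_1$ and $|\eta|\leq c$.

We write $[f]_B=\inf_l\sup_B|f-l|$, the infimum being over affine functions. Suppose $[f]_{B(z,\rho)}\leq\epsilon\rho^2$ for all $z$, with minimizers $l_z$. Then $f^\rho=\sum\chi_zl_z$ satisfies
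\begin{equation}\label{glue}
|f-f^\rho|\leq\epsilon\rho^2,\qquad |D^kf^\rho|_{g_\rho}\leq C_k\epsilon\rho^{2-k}\quad(k\geq2).
\end{equation}

\subsection{Bounded geometry}
Let $\cB$ be the space of smooth functions on $P$ with $|D^kf|_{g_1}$ bounded for each $k\geq0$. Let $\cH$ be the set of potentials with $D^2u\geq cg_0$ for some $c>0$ and with $|D^k(u-u_A)|_{g_1}$ bounded for each $k\geq2$.

A linear program attains its infimum. Hence there is $\epsilon_*>0$ such that, at any $z\in P$, the facets with $\ell_a(z)<\epsilon_*$ have a common point, and so have independent normals. Complete these $\ell_a$ to affine coordinates in which $g_1(z)$ is comparable to the Euclidean metric. On a ball of definite radius, $P$ is then an orthant, and any $u\in\cH$ is $\sum\ell_a\log\ell_a$ (over these facets) plus a function whose derivatives of order at least two are bounded. Subtract the linear part of that function and unwrap the remaining angles. The functions $z_a=e^{(\xi_a+i\theta_a)/2}$ and the remaining $\xi_b+i\theta_b$ are then holomorphic charts of definite size in which the metric is uniformly smooth. So each $u\in\cH$ gives a complete metric with bounded geometry in these charts. Moreover $\nabla u$ is onto, because $u-cu_A$ is convex. Thus the complex manifold is always the toric variety of the fan of $P$.

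Let $u,u'\in\cH$ with $f=u-u'$ bounded. Then $f\in\cB$ by interpolation. On the complex manifold we have $\omega=\omega'+i\p\bar\p\phi$ with $\phi=\varphi-\varphi'$, and
\[
\sup f=-\inf\phi,\qquad \inf f=-\sup\phi .
\]
We denote the moment maps of $\omega$ and $\omega'$ by $x=\nabla\varphi$ and $\hx=\nabla\varphi'$. Then
\begin{equation}\label{breg}
-\phi=f(x)+\mathrm{Br},\qquad \mathrm{Br}=u'(x)-u'(\hx)-\ip{\xi}{x-\hx}\geq0 .
\end{equation}
Along $u'+tf$, at fixed $\xi$, the moment map and the $\log\ell_a$ move with bounded speed. It follows that $\phi$ has bounded derivatives of all orders in the charts and that $\omega\approx\omega'$. Conversely, such bounds on an invariant $\phi$ give bounds for $f$ in $\cB$ and for $u$ in $\cH$. This uses the inverse function theorem and the fact that smooth invariant functions are smooth functions of the moment map.

\begin{lemma}\label{q}
Let $u'\in\cH$, $\rho\geq1$, and suppose $[u-u']_{B(z,\rho)}\leq\epsilon\rho^2$ for all $z$. If $\epsilon$ is small, there is a smooth function $q$ on $P$ with
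\[
|u-q|\leq C\epsilon\rho^2,\qquad cg_\rho\leq D^2q\leq C_\epsilon g_\rho .
\]
Here $c$, $C$ and the smallness depend only on the $\cH$-bounds of $u'$.
\end{lemma}

\begin{proof}
Normalize at $(z,\rho)$. Then $|D^2u'|\leq C(1+1/\delta)$. Integrating along segments gives, for some affine $l$,
\begin{equation}\label{loglip}
|\nabla(u'-l)|\leq C\log(2+1/\delta)\quad\text{on }B_1 .
\end{equation}
Hence $\tilde u=u'(\,\cdot+\epsilon^2\rho^2e)$ satisfies $[u-\tilde u]_{B(z,\rho)}\leq C\epsilon\rho^2$. Since $D^2\tilde u\approx g_{\epsilon\rho}\geq g_\rho$, we may take $q=\tilde u+(u-\tilde u)^\rho$.
\end{proof}

\section{The slices}\label{slices}

We first recall the ALE metrics of \cite{cs,as}. We need estimates for them that remain uniform when edges shrink or disappear.

\subsection{The metrics on the slices}
In this subsection $\nu_a$ means $\nu_a|_E$. Number the normals so that $\det(\nu_a,\nu_b)>0$ for $a<b$, and define $\nu^\perp\in E$ by $\ip{\nu'}{\nu^\perp}=\det(\nu',\nu)$. The unbounded edges of $\Pi_p$ are normal to $\nu_1$ and $\nu_d$. We count missing edges as edges of length zero and put $\tilde\ell_a=\ell_a-\min_{\Pi_p}\ell_a$. Choose $0=h_1\leq\dots\leq h_{d-1}$ so that $h_a-h_{a-1}$ is the $\sigma$-length of the $a$th edge, and put $h_0=-\infty$, $h_d=\infty$. Let $y_1$ be the first vertex. The $h_i$ and $y_1$ are piecewise linear, Lipschitz functions of $p$.

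On the half-plane $\{(H,r):r>0\}$ put
\[
R_t=\sqrt{(H-t)^2+r^2},\qquad Q_i^\pm=\tfrac12\big(R_{h_i}\pm(H-h_i)\big),\qquad Q_0^-=Q_d^+=0,
\]
and
\begin{equation}\label{joyce}
y=y_1+\Big(H\nu_1+\sum_{i=1}^{d-1}(\nu_{i+1}-\nu_i)Q_i^+\Big)^\perp,\qquad \xi=\sum_{a=1}^d\nu_aG_a .
\end{equation}
Here $G_1=\log Q_1^+$, $G_d=\log Q_{d-1}^-$, and $G_a=\log(Q_a^+/Q_{a-1}^+)$ otherwise. Thus $dG_a=-\int_{h_{a-1}}^{h_a}d(1/R_t)\,dt$, and $G_a=0$ if the edge is missing. Let $\nu(t)=\nu_a$ for $h_{a-1}<t<h_a$, and set
\[
\mathsf f=\int\frac{r^2\nu(t)}{2R_t^3}\,dt,\qquad
\mathsf g=\int\frac{(t-H)\nu(t)}{2R_t^3}\,dt=\sum_i\frac{\nu_{i+1}-\nu_i}{2R_{h_i}},\qquad \mathsf V=\det(\mathsf f,\mathsf g).
\]
Then
\begin{equation}\label{diff}
dy=(\mathsf f\,dH+\mathsf g\,r\,dr)^\perp,\qquad d\xi=-2\mathsf g\,dH+2\mathsf f\,dr/r .
\end{equation}
As in \cite{as}, the map $(H,r)\mapsto y$ is a diffeomorphism onto the interior of $\Pi_p$, and $\xi=\nabla v_p$ for a scalar-flat symplectic potential $v_p$, with
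\[
D^2v_p=2\mathsf V(dH^2+dr^2),\qquad \det D^2v_p=4/r^2 .
\]
Integrality of the normals plays no role here. The boundary conditions are read off in the coordinates $(H,r^2)$ along an edge and $(Q_i^+,Q_i^-)$ at a vertex.

\begin{lemma}\label{cs}
Uniformly in $p$,
\[
D^2v_p\approx\sum_a d\ell_a^2/\ell_a\ \text{ on }E,\qquad |D^kv_p|_{D^2v_p}\leq C_k\delta^{1-k/2}.
\]
As a function of $(p,y)$, each $G_a$ is locally Lipschitz in the interior of $P$, with Euclidean gradient at most $C/\ell_a$.
\end{lemma}

\begin{proof}
Let $R_*=\min_iR_{h_i}$. We have
\[
\mathsf V=\iint_{t<t'}\det(\nu(t),\nu(t'))\,\frac{r^2(t'-t)}{4R_t^3R_{t'}^3}\,dt\,dt' .
\]
Replacing $\nu_a$ by $(1,a)$ changes this by a bounded factor and gives $\sum_i1/(2R_{h_i})$. So $\mathsf V\approx1/R_*$. Summation by parts in \eqref{joyce} gives
\[
\tilde\ell_a=\sum_{b>a}\det(\nu_a,\nu_b)(Q_{b-1}^+-Q_b^+)+\sum_{b<a}\det(\nu_b,\nu_a)(Q_b^--Q_{b-1}^-),
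\]
and all terms are non-negative. Let $d_a$ be the distance from $(H,r)$ to $[h_{a-1},h_a]$, and let $R_a^*\geq R_*$ be the distance to the nearer endpoint. Then
\[
\tilde\ell_a\approx Q_a^++Q_{a-1}^-\approx d_a^2/R_a^*\leq R_a^* .
\]
Since $|dQ_i^\pm|^2=Q_i^\pm/R_{h_i}$, we get $|d\tilde\ell_a|^2\leq C\tilde\ell_a/R_*$. So the squared norm of $d\ell_a$ in the metric $D^2v_p$ is at most $C\ell_a$. This is the lower bound for $D^2v_p$.

If the $a$th edge is present then $\tilde\ell_a=\ell_a$. As $|dG_a|\leq C/d_a$, the squared norm of $dG_a$ in this metric is at most $C/\ell_a$. Since $D^2v_p(\eta,\eta)$ is the squared norm of $d\ip{\xi}{\eta}$, the upper bound follows.

On a ball of radius $c\sqrt\delta$ for this metric, the equation $\Delta F=0$ is uniformly elliptic and $F$ has bounded oscillation. The H\"older estimate for $F$, Caffarelli's $C^{2,\alpha}$ estimate and Schauder theory give the higher bounds.

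Finally, by \eqref{diff}, a variation of unit size in $(p,y)$ changes $H$ and the $h_i$ by at most $C$, and changes $r^2$ by at most $CR_*$. The derivatives of $G_a$ in $H$ and $h_i$ are at most $C/R_a^*$, and its derivative in $r^2$ is at most $C/d_a^2$. This gives the last claim.
\end{proof}

For $z\in P$ we define the \emph{frozen model}
\[
U_z(p,y)=\tfrac12|p|^2+v_{p_z}(y)\qquad\text{on }P^z=\bbR^{n-2}\times\Pi_{p_z}.
\]
It is scalar-flat. On $B(z,\rho)$ the functions defining $P$ and $P^z$ differ by at most $C\rho$.

\begin{lemma}\label{limit}
Let $z_j\in P$ and $\rho_j\to\infty$, and normalize at $(z_j,\rho_j)$. Along a subsequence, $P^{z_j}$ converges to a polyhedron, and $U_{z_j}$ converges modulo affine functions, smoothly in the interior, to a function $U_\infty$. Near the origin, $U_\infty$ is the symplectic potential of a smooth K\"ahler metric.
\end{lemma}

\begin{proof}
Convergence follows from Lemma \ref{cs}. Let $R_j$ be the value of $R_*$ at $z_j$. Translate $H$ so that the nearest $h_i$ is $0$, and dilate $H,r,h_i,y$ by the factor $1/\max(R_j,\rho_j^2)$. We may assume that each $h_i$ converges in $[-\infty,\infty]$. Up to constants, \eqref{joyce} then converges to the same formulas for a subset of the normals.

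If $R_j/\rho_j^2$ is bounded, this dilation agrees with the normalization on $E$ up to bounded linear maps, and we are done. If $R_j/\rho_j^2\to\infty$, the dilated base points stay away from the $h_i$. There the convergence is smooth in $(H,r^2)$ up to the boundary. Normalizing magnifies further, so the limit on $E$ is a quadratic form or has the form $y_1\log y_1+cy_2^2$.
\end{proof}

\subsection{The approximate potential}
The function $v_p(y)$ is not regular enough in $p$ to be used directly. We mollify it scale by scale. Fix a large constant $C_1$.

\begin{prop}\label{ubar}
There is $\ub\in\cH$ such that, for all $z\in P$ and all large $\rho$,
\begin{equation}\label{close}
[\ub-U_z(\,\cdot+C_1\rho e)]_{B(z,\rho)}\leq C\rho\log\rho .
\end{equation}
\end{prop}

\begin{proof}
For $k\geq0$ put
\[
I_k(p,y)=v_p(y+4^ke)-v_p(y+4^{k+1}e)=-\int_{4^k}^{4^{k+1}}\ip{\xi(p,y+te)}{e}\,dt .
\]
Where $\delta\geq-4^k/2$, Lemma \ref{cs} gives, for $\eta\in E$,
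\[
|\p_pI_k|\leq C,\qquad |\p_p\p_\eta I_k|\leq C\sum_a\frac{|\ip{\nu_a}{\eta}|}{\ell_a+4^k}.
\]
Let $J_k$ be the mollification of $I_k$ in $p$ at scale $c2^k$, so that $|\p_p^2J_k|\leq C2^{-k}$. Fix $B=B(z,\rho)$ and put $Z_k=J_k(p,y)-I_k(p_z,y)$. There are three ranges of $k$.

Suppose $2^k>\rho$. Then $Z_k(p,y_z)$ is within $C\rho^22^{-k}$ of an affine function of $p$, and
\[
|Z_k(p,y)-Z_k(p,y_z)|\leq C2^k\sum_a\frac{\rho\sqrt{\ell_a(z)+\rho^2}}{\ell_a(z)+4^k}.
\]
Summing over these $k$ gives $\sum[Z_k]_B\leq C\rho$.

If $C_1\rho\leq4^k\leq\rho^2$, then $|Z_k|\leq C\rho$.

If $4^k<C_1\rho$, then $[J_k]_B\leq C4^k\log\rho$. Indeed $|J_k-I_k|\leq C2^k$, and for $1\leq t\leq C\rho$ the oscillation of $\ip{\xi}{e}$ on $B+te$ is at most $C\log\rho$. To see the latter, move by $\rho^2e$ and then across, using Lemma \ref{cs}.

The functions $I_k(p_z,y)$ form a telescoping series modulo affine functions. Hence $\tilde u=\frac12|p|^2+\sum_k(J_k-l_k)$ converges on $P$ for suitable affine $l_k$, and $\tilde u$ satisfies \eqref{close}. Here we use that changing the shift $C_1\rho$ by a bounded factor costs $C\rho\log\rho$, as in \eqref{loglip}.

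It remains to smooth $\tilde u$. Fix a large $\rho_0$. On $B(z,\rho_0)$, the function $\tilde u(\,\cdot+\rho_0^2e)$ is within $C\rho_0\log\rho_0$ of some $V_z=U_z(\,\cdot+\rho_0^2e)+l_z$. By Lemma \ref{cs}, $D^2V_z\approx g_{\rho_0}$, and the higher derivatives of $V_z$ are bounded after normalizing. By interpolation, neighbouring $V_z$ are $C^2$-close after normalizing. So $q_0=\sum\chi_zV_z$ has $D^2q_0\approx g_{\rho_0}$ and bounded higher derivatives. Put
\[
\ub=q_0+\sum_a\ell_a\log\frac{\ell_a}{1+\ell_a}.
\]
Each added term is bounded and has second derivative $\ell_a^{-1}(1+\ell_a)^{-2}$ in $\ell_a$. So $\ub\in\cH$, and \eqref{close} holds.
\end{proof}

\section{The determinant of the Hessian}\label{determinant}

In this section we prove three pointwise estimates. The first two rest on the following observation. At an interior maximum of $F-V(\xi)-W(x)$ we have $\nabla_\xi F=\nabla V+(D^2u)^{-1}\nabla W$. Since $\Delta W=u^{ij}W_{ij}+\ip{\nabla W}{\nabla_\xi F}$, at that point
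\begin{equation}\label{mp}
0\geq-S-\Delta V-u^{ij}(W_{ij}+W_iW_j)-\ip{\nabla W}{\nabla V}.
\end{equation}
We write $\tr_uM=u^{ij}M_{ij}$.

\begin{prop}\label{holder}
There is $\epsilon_0>0$ with the following property. Let $u\in\cH$ and $\rho\geq1$, and suppose that $S(u)\leq K\rho^{-2}$ and
\begin{equation}\tag{$H_\rho$}
[u-\ub]_{B(z,\rho)}\leq\epsilon_0\rho^2\quad\text{for all }z\in P .
\end{equation}
Then, after normalizing at any $(z,\rho)$ and subtracting an affine function, $\|u\|_{C^{3/4}(B_1)}\leq C(K)$.
\end{prop}

\begin{proof}
Take $q$ from Lemma \ref{q}, and put $\Lambda=u-q+C\epsilon_0\rho^2$ with $C$ such that $\Lambda\approx\epsilon_0\rho^2$. By \eqref{loglip} there are affine functions $l_z$ with $|u-l_z|\leq C\rho^2$ on $B(z,C\rho)$. Fix $\gamma>0$ with $\gamma c_a\leq\frac12$ for all $a$. Put $F_\rho=-\log\det g_\rho$ and, for $0<\kappa<1$ and a base point $o$,
\[
b=\sum\chi_z\big(F_\rho(z)-\gamma\p_el_z\big)+\kappa w_{o,\rho}.
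\]
Neighbouring coefficients differ by at most $C$. So $|D^kb|_{g_\rho}\leq C\rho^{-k}$ for $k=1,2$, with $C$ independent of $\epsilon_0$.

Because $u\in\cH$ and $\gamma c_a\leq\frac12$, the function
\[
\Phi=F-\gamma\p_eu-b-\tfrac12\log(\Lambda/\rho^2)
\]
tends to $-\infty$ at $\p P$ and at infinity. At its maximum, apply \eqref{mp} with $V=\gamma\ip{\xi}{e}$ and $W=b+\frac12\log\Lambda$. We have $\Delta V=0$ and
\[
W_{ij}+W_iW_j\leq b_{ij}+2b_ib_j+\Lambda_{ij}/(2\Lambda).
\]
Therefore
\[
\frac{\tr_uD^2q-n-\gamma\p_e(u-q)}{2\Lambda}\leq\rho^{-2}(K+C+C\tr_ug_\rho).
\]
For small $\epsilon_0$ the last term is absorbed on the left. By convexity $\p_e(u-q)\leq C$. So $\tr_ug_\rho$ and $|\p_e(u-q)|$ are bounded by $C(K)$ at the maximum. There $F-F_\rho=\log\det((D^2u)^{-1}g_\rho)\leq C(K)$, and $|\p_e(q-l_z)|\leq C$ for nearby $z$. So $\Phi\leq C(K)$.

Let $\kappa\to0$, normalize at $(z,\rho)$, and subtract $l_z$. We obtain $e^F\leq C(K)e^{\gamma\p_eu}$ on $B_1$. By convexity $\p_{e+\eta}u\leq C$ for $|\eta|\leq c$, that is, $c|\xi|\leq C-\p_eu$. Since $dx=e^Fd\xi$,
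\[
\int_{B_1}|\nabla u|^{4n}dx\leq C(K)\int_{\bbR^n}|\xi|^{4n}e^{-c|\xi|}d\xi .
\]
Morrey's inequality on the convex set $B_1$ finishes the proof.
\end{proof}

For the rest of this section $u,u'\in\cH$, and $f=u-u'$ is bounded. Constants may depend on the $\cH$-bounds of $u'$, but not on those of $u$. We put $\cF=\log(\omega^n/\omega'^n)=F-F'$, where $F$ and $F'$ are compared at the same $\xi$.

\begin{prop}\label{sup}
There is $K_1$ with the following property. Let $m\geq1$, and suppose that $f\geq-m$ and $S(u)\leq K$ on $P$, and that $S(u)\leq-K_1$ wherever $f\geq m$. Then $f\leq C(K)m$ and $\cF\leq C(K)m$.
\end{prop}

\begin{proof}
Apply Lemma \ref{q} to $u'$ itself with $\rho=1$. Then $|u'-q|\leq C$ and $D^2q\approx g_1$. Put $\Lambda=u-q+m+C\geq1$. Let $w=w_{o,1}(\hx)$ and $V=F'+\kappa w+\lambda\phi$, regarded as functions of $\xi$. We have $\Delta\phi=n-\tr_\omega\omega'$ and $|\Delta(F'+\kappa w)|\leq C\tr_\omega\omega'$. So $\Delta V\leq\lambda n$ for large $\lambda$.

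The function $\Phi=F-V-\log\Lambda$ attains its maximum on $X$. The maximum is not over $\p P$, because there $\p_e(-\log\Lambda)=+\infty$ and the other terms are smooth. By \eqref{mp},
\begin{equation}\label{atmax}
\tr_uD^2q+\ip{\nabla q(x)-\xi}{\,\zeta+\lambda(x-\hx)}\leq n+(S+\lambda n)\Lambda,
\end{equation}
where $\zeta=\nabla_\xi(F'+\kappa w)$. Put
\[
\mathfrak d=\ip{\nabla q(x)-\nabla q(\hx)}{x-\hx},\qquad Y=\sum_a\log_+\frac1{\ell_a(\hx)} .
\]
We bound the pairing in \eqref{atmax} from below in three steps.

First, $\ip{\nabla q(x)-\xi}{x-\hx}$ differs by at most $C$ from
\[
\mathrm{Br}+q(\hx)-q(x)-\ip{\nabla q(x)}{\hx-x}.
\]
Write both Taylor remainders as integrals and use $D^2u'\geq cD^2q$. This shows that the sum is at least $\frac12\mathrm{Br}+c\mathfrak d$.

Second, the charts of section \ref{background} show that $|\zeta|_{g_1(\hx)}\leq C$ and $\ip{\nu_a}{\zeta}=1+O(\ell_a(\hx))$. They also show that $\nabla q(\hx)-\xi$ is $\sum\nu_a\log_+(1/\ell_a(\hx))$ plus a $g_1$-bounded covector. Hence $\ip{\nabla q(\hx)-\xi}{\zeta}\geq Y-C$.

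Third, along the segment from $\hx$ to $x$ each $\sqrt{1+\ell_a}$ varies by at most $C\sqrt{\mathfrak d}$. So $g_1$ varies by a factor of at most $C(1+\mathfrak d)$. By Cauchy--Schwarz, $|\ip{\nabla q(x)-\nabla q(\hx)}{\zeta}|\leq C(1+\mathfrak d)$.

Now fix $\lambda$ large and put $K_1=\lambda n+1$. Then \eqref{atmax} gives
\[
c\,(\tr_ug_1+Y+\mathfrak d+\mathrm{Br})\leq C+(S+\lambda n)\Lambda .
\]
If $f(x)\geq m$ this forces $\Lambda\leq C$. Otherwise $\Lambda\leq Cm$ by definition. In both cases $f(x)$ and the left side are at most $C(K)m$. At this point, \eqref{breg} gives $-\phi\leq C(K)m$, and
\[
\cF\leq n\log\tr_ug_1+Y+C\log(2+\mathfrak d)\leq C(K)m .
\]
Letting $\kappa\to0$, we get $\cF-\lambda\phi-\log\Lambda\leq C(K)m$ on $X$.

Let $N=\sup f=-\inf\phi$. At a minimum of $\phi+\kappa w$ we have $\cF\geq-C\kappa$, and $\phi$ tends to $-N$ at these points as $\kappa\to0$. So $\lambda N\leq C(K)m+\log(N+m+C)$. This bounds $N$, and then $\cF$.
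\end{proof}

\begin{prop}\label{reg}
Suppose $|f|\leq K$ and $S(u)=k-\beta(f)$, where $k\in\cB$ and $\beta$ is smooth. Then $f$ is bounded in $\cB$ and $u$ is bounded in $\cH$, in terms of $K$ and the bounds for $u'$, $k$ and $\beta|_{[-K,K]}$.
\end{prop}

\begin{proof}
We follow \cite{cc}, adding weights. We have $\Delta\cF=\tr_\omega\Ric(\omega')-S$ with $S$ bounded. Proposition \ref{sup}, with $m=K+1$, gives $\cF\leq C$. At a minimum of $\cF+\lambda\phi+\kappa w$, with $\lambda$ large, we get $\tr_\omega\omega'\leq C$. Hence $\cF\geq-C$ everywhere.

Let $U=\tr_{\omega'}\omega$. The Aubin--Yau inequality is $\Delta\log U\geq U^{-1}\Delta'\cF-C\tr_\omega\omega'$. Given $j\geq2$, put $h=j\cF+\lambda\phi+w_{z,1}(\hx)$ and $Z=Ue^{-h-\cF}$. For $\lambda$ large in terms of $j$,
\[
\Delta\log Z\geq(jU)^{-1}\Delta'h+\tr_\omega\omega'-C_j .
\]
Multiply by $Z^j\omega^n$ and integrate over $X$. We have $U^{-1}Z^j\omega^n=Z^{j-1}e^{-h}\omega'^n$, and
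\begin{align*}
\int Z^{j-1}e^{-h}\Delta'h\,\omega'^n&\geq-\frac{(j-1)^2}{4}\int Z^{j-1}e^{-h}|\nabla\log Z|^2_{\omega'}\,\omega'^n\\
&\geq-\frac{j^2}4\int Z^j|\nabla\log Z|^2_\omega\,\omega^n .
\end{align*}
The left side contributes $-j\int Z^j|\nabla\log Z|_\omega^2\,\omega^n$, so we obtain $\int Z^j(\tr_\omega\omega'-C_j)\,\omega^n\leq0$. Since $\tr_\omega\omega'\geq cU^{1/(n-1)}$, it follows that $U$ is bounded in $L^j$ on every chart, for every $j$.

The rest is local. Bochner's formula and $\Ric(\omega)=\Ric(\omega')-i\p\bar\p\cF$ give
\[
e^{-\cF/2}\Delta\big(e^{\cF/2}|\nabla\cF|^2\big)\geq|\p\bar\p\cF|^2-CU^{n-1}|\nabla\cF|^2+2\ip{\nabla\Delta\cF}{\nabla\cF},
\]
with norms taken in $\omega$. Also $\Delta U\geq-CU|\p\bar\p\cF|-CU^n$. So $Q=e^{\cF/2}|\nabla\cF|^2+U$ satisfies
\[
\Delta Q\geq-CU^{n}Q+2e^{\cF/2}\ip{\nabla\Delta\cF}{\nabla\cF}.
\]
Multiply by $\eta^2Q^{j-1}$ for a cut-off $\eta$. Integrate the last term by parts, and use $|\Delta\cF|\leq CU^{n-1}$. This gives
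\[
\int\eta^2|\nabla Q^{j/2}|_\omega^2\leq Cj^C\int(\eta^2+|\nabla\eta|_{\omega'}^2)\,U^CQ^j .
\]
As $U$ lies in every $L^j$, H\"older's inequality bounds the $W^{1,2-\epsilon}$ norm of $\eta Q^{j/2}$ for $\omega'$ by the $L^{2+\epsilon}$ norm of $Q^{j/2}$. Moser iteration then bounds $Q$ by its local $L^1$ norm. That norm is bounded, as one sees by multiplying the equation for $\cF$ by $\eta^2\cF$.

Thus $\omega\approx\omega'$ and $\cF$ is Lipschitz. By \cite{wa}, $\phi$ is bounded in $C^{2,\alpha}$. In a chart, $\ell_a(x)/|z_a|^2$ is the mean of $\omega_{a\bar a}$ over a disc in the $z_a$ variable. Together with \eqref{breg}, this shows that $x$ and $f(x)$, and hence $S$, are bounded in $C^{i-2,\alpha}$ when $\phi$ is bounded in $C^{i,\alpha}$. Schauder theory for $\cF$ and then for $\phi$ gives a $C^{i+2,\alpha}$ bound, and we conclude by induction.
\end{proof}

\section{The penalized equation}\label{penalized}

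Let $T$ be large and put $K_0=1+\sup|S(\ub)|$. Choose a smooth function $\beta$ with $\beta'>0$ and $\beta>-3K_0$ such that
\[
\beta(t)=T^{-4}t\ \text{ on }[-2K_0T^4,T^2],\qquad \beta(t)\geq\max(T^{-4}t,\ t-T^2-1)\ \text{ for }t\geq0 .
\]
The aim of this section is the following existence result.

\begin{prop}\label{exist}
There is $u_T\in\cH$ with $S(u_T)=-\beta(u_T-\ub)$. With $C$ independent of $T$, it satisfies
\[
|u_T-\ub|\leq CT^2,\qquad S(u_T)\leq CT^{-2},\qquad \avg_{B(z,T)}|S(u_T)|\leq CT^{-2}.
\]
\end{prop}

\begin{proof}
For $\theta\in[0,1]$ we look for $u\in\cH$, with $f=u-\ub$ bounded, solving
\begin{equation}\label{path}
S(u)+\beta(f)=(1-\theta)S(\ub).
\end{equation}
For $\theta=0$ we take $u=\ub$.

\emph{Openness.} At a solution $u$, perturb the K\"ahler potential by a small invariant $\phi$ in the uniform space $C^{4,\alpha}(X)$. Evaluate the difference of the two sides of \eqref{path} at the new moment map. By \eqref{breg} and the end of the proof of Proposition \ref{reg}, this is a smooth map into $C^\alpha(X)$. Its derivative is $-(\mathcal L+\beta'(f))$, where
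\[
\mathcal L\phi=(u^{ia}\phi_{ab}u^{bj})_{ij}
\]
is the Lichnerowicz operator \cite{d0}. Now $\mathcal L\geq0$ and $\inf\beta'(f)>0$. So the operator is coercive on $L^2$. By G\aa rding's inequality it remains coercive with the weights $e^{-\kappa w_{z,1}}$, for small $\kappa$ and uniformly in $z$. The doubling property and Schauder estimates then show that it is invertible on the uniform H\"older spaces. Solutions are regular by the same bootstrap as before.

\emph{Closedness.} By Proposition \ref{reg} it is enough to bound $f$. Let $N\geq\max(1,\sup|f|)$ and $\rho=K\sqrt N$. Put $\eta=e^{-w_{z,\rho}}$ and $\Psi=f-f^2/(4N)$. The concavity of $\Psi$ in $f$ absorbs the terms containing $\nabla f$, so
\[
u^{ij}(\eta\Psi)_{ij}\leq\eta\Big(2n-\tfrac12\tr_uD^2\ub+CN\rho^{-2}\tr_ug_\rho\Big)\leq2n\eta
\]
once $K$ is a large constant. Moreover $\int_{\p P}\eta\,d\sigma\leq C\rho^{-2}\int_P\eta$. So \eqref{parts} gives
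\begin{equation}\label{avg}
\int_P\big(\beta(f)-(1-\theta)S(\ub)\big)\Psi\,\eta\leq C\int_P\eta .
\end{equation}
It follows that $\avg_{B(z,\rho)}|f|\leq M$ for all $z$, where $M=C(T)\geq T^2$ in general and $M=CT^2$ when $\theta=1$.

Now take $N=\sup|f|$, and suppose $N/M\to\infty$ along a sequence of solutions. After normalizing at any $(z,\rho)$, the functions $f$ are bounded and tend to $0$ in $L^1$. They are uniformly semiconvex on $\{\delta\geq t\}$, so they tend to $0$ uniformly there, for each $t>0$. Convexity of $u$ along $e$ and the bound $\p_e^2\ub\leq C/\delta$ give
\[
f(x)\geq2f(x+te)-f(x+2te)-Ct .
\]
So, in the original units, $f\geq-o(N)$. We also have $S(u)\leq4K_0$ everywhere, and $S(u)\leq-K_1$ where $f\geq T^2+C$. Proposition \ref{sup} then gives $N\leq o(N)+CT^2$, a contradiction. Hence $\sup|f|\leq CM$.

This proves existence and the first estimate. The second follows from the first. For the third, use \eqref{avg} with $N=CT^2$ and the inequality $|\beta(f)|\leq CT^{-2}(1+\beta(f)\Psi)$.
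\end{proof}

\section{The estimates at large scales}\label{large}

We now compare $u_T$ with the frozen models. This is the part of the proof that produces bounds independent of $T$.

\subsection{An energy inequality}
Let $u\in\cH$, let $\rho$ be large, and normalize at $(z,\rho)$. Put $\tau=C_1/\rho$. In $B_1$ the domain $P$ lies between $P^z+\frac\tau2e$ and $P^z-\frac\tau2e$. Define
\[
U=U_z(\,\cdot+\tau e),\qquad
\Theta=\begin{cases}\big(D^2U_z(\,\cdot-\tau e)\big)^{-1}&\text{on }P^z+\tau e,\\ 0&\text{elsewhere,}\end{cases}
\]
and $f=u-U-l$, with $l$ affine. Put $M=(D^2u)^{-1}-\Theta$.

Subtract \eqref{parts} for $P^z+\tau e$ from \eqref{parts} for $P$. The two boundaries are graphs in the direction $e$ whose heights differ by $O(\tau)$. Their measures have the same densities $1/c_a$, except on a set of measure $O(\tau)$. The last statement uses that the $\nu_a|_E/c_a$ are distinct. So, for $\psi$ supported in $\{|x|<1\}$,
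\begin{equation}\label{weak}
-\int M^{ij}\psi_{ij}=\int S\psi+O\big(\sqrt\tau\,\|\psi\|_{C^{3/4}}\big).
\end{equation}

Let $\Omega=\{\delta\geq\sqrt\tau\}$, and call its complement the collar. By Lemma \ref{cs}, $\Theta\leq C(D^2U)^{-1}$ everywhere, and $\Theta=(1+O(\sqrt\tau))(D^2U)^{-1}$ on $\Omega$. Let $\lambda_i$ be the eigenvalues of $D^2u$ relative to $D^2U$. Define
\[
\cE=\sum_i(\lambda_i+\lambda_i^{-1}-2)\ \text{ on }\Omega,\qquad
\cE=\tr_uD^2U+\Theta^{ij}u_{ij}\ \text{ on the collar}.
\]
Let $\mathfrak e$ equal $\sqrt\tau$ on $\Omega$ and $1$ on the collar, so that $\int_{B_1}\mathfrak e\leq C\sqrt\tau$. Diagonalizing, we find
\begin{equation}\label{alg}
\begin{gathered}
-M^{ij}f_{ij}\geq\tfrac12\cE-C\mathfrak e,\qquad |\Theta^{ij}f_{ij}|\leq C(\sqrt\cE+\cE+\mathfrak e),\\
M=M_1+M_2,\qquad 0\leq M_1\leq C\cE(D^2U)^{-1},\qquad \pm M_2\leq C(\sqrt\cE+\mathfrak e)\Theta .
\end{gathered}
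\end{equation}
On $\Omega$, the matrix $M_1$ is the part of $(D^2u)^{-1}-(D^2U)^{-1}$ on which $\lambda_i<\frac12$. On the collar, $M_1=(D^2u)^{-1}$. We write $|\nabla f|_\Theta^2=\Theta^{ij}f_if_j$.

\begin{lemma}\label{cacc}
Fix $\Lambda$ and $N$. Suppose $\|f\|_{C^{3/4}(B_1)}\leq\Lambda$ and $|f|\leq s$, where $s\geq\tau$ is small in terms of $\Lambda$ and $N$. Suppose also that $-Sf\geq\mu f^2-\mathfrak s$, with a constant $\mu\geq0$ and a function $\mathfrak s\geq0$. Put
\[
\mathcal R=\sqrt\tau+\int_{B_1}\mathfrak s+s^N\Big(1+\mu+\int_{B_1}|S|\Big).
\]
Then, with $C=C(\Lambda,N)$,
\[
\int_{B_{1/2}}\big(\cE+|\nabla f|_\Theta^2\big)\leq C\int_{B_1}f^2+C\mathcal R .
\]
If $\mu\geq1/s$, then also $\mu\int_{B_{1/2}}f^2\leq C\mathcal R$.
\end{lemma}

\begin{proof}
\emph{Step 1: $|\nabla f|_\Theta\leq a:=Cs^{1/4}$ on $B_{0.9}$.}
At a point of $P^z+\tau e$, use $p$ and the two smallest defining functions $y_1,y_2$ of this domain as coordinates. Then
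\[
|\nabla f|_\Theta^2\approx|\p_pf|^2+y_1(\p_1f)^2+y_2(\p_2f)^2 .
\]
The $p$-lines stay in $P$, and $f''\geq-1$ along them. So $|\p_pf|\leq C\sqrt s$. Along the $i$th coordinate line we have $f''\geq-C/y_i$ for $|t|\leq cy_i$. Hence, for such $t$,
\[
|\p_if|\leq C\min(s,t^{3/4})/t+Ct/y_i .
\]
Take $t=c\sqrt{sy_i}$ if $y_i\geq s$, and $t=cy_i$ otherwise.

\emph{Step 2: a crude bound.}
Let $X(r)=\int_{B_r}(\cE+|\nabla f|^2_\Theta+\mu f^2)$. We claim that
\[
X(3/4)\leq C\Big(1+\mu+\int_{B_1}|S|\Big).
\]
For a cut-off $\eta$, formula \eqref{parts} on $P^z+\tau e$ with $\psi=\eta f$ bounds $\int\eta\,\Theta^{ij}u_{ij}$. Next let $\zeta=c\,(0.8-|x|^2)$, with $c$ so small that $D^2(U+\zeta)\geq\frac12D^2U$. For $\psi=(\zeta-f)_+^3$ we have
\[
u^{ij}\psi_{ij}\geq3(\zeta-f)_+^2\big(\tfrac12\tr_uD^2U-n\big).
\]
So \eqref{parts} on $P$ bounds $\int_{B_{3/4}}\tr_uD^2U$. The claim follows.

\emph{Step 3: interpolation.}
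Let $\frac12\leq r<r'\leq\frac34$, $h=r'-r$ and $2\sqrt\tau\leq t\leq ch$. On $\Omega$ we have $\delta|\p_e^2f|\leq C(\sqrt\cE+\cE)$. Apply Taylor's formula on a line parallel to $e$, and use $|f|\leq a$. At any point of the line with $\sqrt\tau\leq\delta\leq t$ this gives
\begin{equation}\label{line}
f^2\leq Ct^{-1}\int f^2\,d\delta+C(t+a)\int\cE\,d\delta ,
\end{equation}
the integrals being over $\sqrt\tau\leq\delta\leq t$. By H\"older continuity the same holds in the collar, with an extra term $C\sqrt\tau$. In particular \eqref{line} controls the integral of $f^2$ over the boundary of $P^z+\tau e$. Now apply \eqref{parts} on that domain to $\eta^2f^2$, and use \eqref{alg}. We get
\begin{equation}\label{interp}
\int_{B_{r+h/2}}|\nabla f|_\Theta^2\leq C(t+a)\int_{B_{r'}}\cE+Ct^{-2}\int_{B_{r'}}f^2+C\sqrt\tau .
\end{equation}

\emph{Step 4: the equation.}
Let $\eta$ equal $1$ on $B_r$ and vanish outside $B_{r+h/2}$. Use \eqref{weak} with $\psi=\eta^2\Psi(f)$, where $\Psi(f)=f-f^2/(8a)$. We have
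\[
-M^{ij}\psi_{ij}=-\eta^2\Psi'M^{ij}f_{ij}+\frac{\eta^2}{4a}M^{ij}f_if_j-4\eta\Psi'M^{ij}f_i\eta_j-\Psi M^{ij}(\eta^2)_{ij}.
\]
Since $M_1\geq0$, completing the square shows that its contribution to the last three terms is at least $-Cah^{-2}\cE$. By Step 1, the contribution of $M_2$ is at least $-Ch^{-2}(\sqrt\cE+\mathfrak e)(|\nabla f|_\Theta+|f|)$.

Given a small $\kappa>0$, use Young's inequality and \eqref{interp} with $t=c\kappa^2h^4$. We obtain
\[
X(r)\leq(\kappa+C_\kappa ah^{-12})X(r')+C_\kappa h^{-12}\Big(\int_{B_{r'}}f^2+\sqrt\tau+\int_{B_1}\mathfrak s\Big),
\]
valid as long as $C_\kappa ah^{-12}\leq\kappa$. (In this range $t\geq2\sqrt\tau$, because $a\geq\tau^{1/4}$.) If $\mu\geq1/s$, then $\int_{B_{r'}}f^2\leq aX(r')$, and this term can be dropped after enlarging $C_\kappa$.

Iterate with $h=2^{-i-3}$, $i=0,1,\dots$, for as long as the inequality is valid. This allows $\frac1{12}\log_2(1/a)-C_\kappa$ steps. For $\kappa$ small in terms of $N$, the error terms form a convergent series and the last term is at most $Cs^NX(3/4)$. Step 2 finishes the proof.
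\end{proof}

\subsection{The scale of the penalty}

\begin{prop}\label{top}
There is $\gamma_1>0$ such that $|u_T-\ub|\leq T^{2-\gamma_1}$ for large $T$. In particular $S(u_T)=-T^{-4}(u_T-\ub)$.
\end{prop}

\begin{proof}
By Proposition \ref{exist}, Proposition \ref{holder} applies at a fixed multiple of the scale $T$. Since $|u_T-\ub|\leq CT^2$, it follows that $T^{-2}(u_T-\ub)$ is bounded in $C^{3/4}$ at scale $T$.

Let $K=T^{c}$, with $c>0$ to be chosen, and normalize at $(z,KT)$. Let $f_0$ be the normalized $u_T-\ub$. Then $|f_0|\leq CK^{-2}$. Also $\|f_0\|_{C^{3/4}(B_1)}\leq C$, because $g_T\leq K^2g_{KT}$. By \eqref{close} we can choose $l$ so that $f=f_0+O(\sqrt\tau)$, and $f$ is bounded in $C^{3/4}$ by \eqref{loglip} and its analogue for $U$.

We have $-Sf_0\geq K^4f_0^2$ and $\int_{B_1}|S|\leq CK^2$. So Lemma \ref{cacc} applies with
\[
s=CK^{-2},\qquad \mu=\tfrac12K^4,\qquad \mathfrak s=C\sqrt\tau\,(K^4+|S|).
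\]
Given $N$, choose $c$ so small that $K^{2N}\sqrt\tau\leq1$. Then $\int_{B_{1/2}}f_0^2\leq CK^{-2N}$. If $N$ is large in terms of $n$, the H\"older bound gives $|f_0(z)|\leq K^{-3}$. That is, $|u_T-\ub|(z)\leq T^2/K$.
\end{proof}

\subsection{Passing to smaller scales}
Put $\gamma=\min(\gamma_1,\frac14)$, and define the excess
\[
\mathfrak b(z,\rho)=\rho^{-2}\inf_l\Big(\avg_{B(z,\rho)}(u_T-\ub-l)^2\Big)^{1/2}.
\]
By Proposition \ref{top}, $\rho^2|S(u_T)|\leq\rho^{-\gamma}$ for $\rho\leq T$.

\begin{lemma}\label{decay}
There are $b_0,\theta_0>0$, independent of $T$, with the following property. Suppose $\rho\leq T$, that $u_T$ satisfies $(H_\rho)$, and that $\rho^{-\gamma}/b_0\leq\mathfrak b(z,\rho)\leq b_0$. Then
\[
\mathfrak b(z,\theta\rho)\leq\theta^{-\gamma}\mathfrak b(z,\rho)\quad\text{for some }\theta\in[\theta_0,\tfrac12].
\]
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence with $b=\mathfrak b(z,\rho)\to0$ and $\rho^{-\gamma}/b\to0$ for which the conclusion fails for each fixed $\theta\leq\frac12$, from some index on. Normalize, and choose $l$ to minimize $\int_{B_1}f^2$. By \eqref{close}, $\int_{B_1}f^2\leq Cb^2$.

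By Proposition \ref{holder}, $f$ is bounded in $C^{3/4}$. So $|f|\leq Cb^{c}$ for some $c=c(n)>0$. We have $\sqrt\tau=o(b^2)$ and $\sup|S|=o(b)$. Lemma \ref{cacc}, with $\mu=0$, $\mathfrak s=S^2+f^2$ and $N$ large, gives
\[
\int_{B_{1/2}}\big(\cE+|\nabla f|_\Theta^2\big)\leq Cb^2 .
\]
Pass to the limit $U_\infty$ of Lemma \ref{limit}. By Rellich's theorem, $f/b$ subconverges in $L^2$ on compact subsets of the interior to a function $h$. By \eqref{line}, the integral of $f^2$ over $B_{1/3}\cap\{\delta<t\}$ is at most $Ctb^2$. So the convergence is strong in $L^2(B_{1/3})$. The gradient of $h$ is square integrable for the limit metric.

Let $Y$ equal $D^2f/b$ on $\Omega\cap\{\cE\leq1\}$ and $0$ elsewhere. Its norm relative to $D^2U$ is bounded in $L^2$. On $\Omega$, the difference $D^2f/b-Y$ tends to $0$ in $L^1$. So $Y$ converges weakly to $D^2h$ in the interior, and $|D^2h|$ is square integrable. Moreover
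\[
M=-b\,(D^2U)^{-1}Y(D^2U)^{-1}+O(\cE+\mathfrak e).
\]
Divide \eqref{weak} by $b$ and pass to the limit. We get
\begin{equation}\label{lin}
\int U_\infty^{ia}U_\infty^{jb}h_{ab}\psi_{ij}=0
\end{equation}
for all $\psi$ that are smooth up to the boundary and supported near the origin.

Lift $h$ to the smooth K\"ahler manifold given by Lemma \ref{limit}. There, $D^2h$ corresponds to $\bar\p\nabla^{1,0}h$ \cite{d0}. The divisors have real codimension two, and $\nabla h$ and $\bar\p\nabla^{1,0}h$ are in $L^2$. So cut-offs along the divisors contribute nothing, and \eqref{lin} says that $\mathcal Lh=0$ as a distribution. Hence $h$ is smooth, and so it is a smooth function of $x$ up to the boundary near the origin.

Thus $[h]_{B_\theta}\leq C_h\theta^2$ for small $\theta$. Since $B(z,\theta\rho)\subset B_\theta$ has volume at least $c(\theta)$, we get $\limsup\mathfrak b(z,\theta\rho)/b\leq C_h$. This is a contradiction when $\theta^{-\gamma}>C_h$.
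\end{proof}

We can now prove the main result of this section.

\begin{prop}\label{scales}
There are $C,\gamma_2,\rho_2>0$, independent of $T$, such that
\[
[u_T-\ub]_{B(z,\rho)}\leq C\rho^{2-\gamma_2}\qquad\text{for all }z\in P\text{ and }\rho\geq\rho_2 .
\]
\end{prop}

\begin{proof}
For $\rho\geq T/2$ this follows from Proposition \ref{top}. Suppose that $(H_\rho)$ holds for all $\rho\in[\rho_*,T]$, where $\rho_*$ is large. Fix $z$. We construct a decreasing sequence of scales, starting at $T$, on which $\rho^\gamma\mathfrak b(z,\rho)\leq K_2$. Here $K_2$ is a large multiple of $1/b_0$. The bound holds at $\rho=T$.

If $\rho^\gamma\mathfrak b(z,\rho)\leq1/b_0$, we pass to $\rho/2$, and the bound persists by doubling. Otherwise Lemma \ref{decay} applies, since $K_2\rho_*^{-\gamma}\leq b_0$. We then pass to $\theta\rho$, and $\rho^\gamma\mathfrak b$ does not increase. Consecutive scales have ratio at least $\theta_0$. So $\mathfrak b(z,\rho)\leq C\rho^{-\gamma}$ on $[\rho_*,T]$, with $C$ independent of $\rho_*$ and $T$.

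Interpolating with Proposition \ref{holder} gives the stated estimate on $[\rho_*,T]$, with fixed $C$ and $\gamma_2$. If $4C\rho_*^{-\gamma_2}\leq\epsilon_0$, this implies $(H_\rho)$ on $[\rho_*/2,T]$. So we can keep halving $\rho_*$ until it reaches a fixed constant.
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
\emph{Existence.} Fix $\rho\geq\rho_2$ large and put $u'_T=\ub+(u_T-\ub)^\rho$. By Proposition \ref{scales} and \eqref{glue}, the potentials $u'_T$ are bounded in $\cH$ and $|u_T-u'_T|\leq C$. We have
\[
S(u_T)=-T^{-4}(u'_T-\ub)-T^{-4}(u_T-u'_T),
\]
and the first term is bounded in $\cB$. By Proposition \ref{reg}, the $u_T$ are bounded in $\cH$. After subtracting affine functions, a subsequence converges as $T\to\infty$ to some $u\in\cH$. Since $|S(u_T)|\leq T^{-2}$, the limit is scalar-flat. Completeness, the curvature bounds and the first part of \eqref{asym} hold for every element of $\cH$.

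Let $\delta(z)$ be large and put $\rho=c\sqrt{\delta(z)}$. By Propositions \ref{ubar} and \ref{scales}, $[u-U_z]_{B(z,\rho)}\leq C\rho^{2-c}$. Both $u$ and $U_z$ are scalar-flat with Hessian $\approx g_0$. So they satisfy the interior estimates of Lemma \ref{cs} on this ball. Interpolation gives the second part of \eqref{asym}.

\emph{Uniqueness.} Let $u_0,u_1$ be scalar-flat potentials satisfying \eqref{asym} with an exponent $\gamma<\frac12$. Put $f=u_1-u_0$ and $u_t=u_0+tf$. Then $f$ is smooth on $P$. Let $\mathfrak b(\rho)$ be its excess on $B(o,\rho)$, defined as above. Integrating $|D^2f|_{g_0}\leq C\delta^{-\gamma}$ twice along segments gives $\mathfrak b(\rho)\leq C\rho^{-2\gamma}$. By \eqref{parts},
\[
\int_P\int_0^1u_t^{ia}u_t^{jb}f_{ab}\psi_{ij}\,dt\,dx=0
\]
for all smooth compactly supported $\psi$.

Normalize at $(o,\rho)$. Steps 3 and 4 of Lemma \ref{cacc} apply to this linear equation with $\Theta=(D^2u_0)^{-1}$, $\cE=|D^2f|^2_{g_0}$, $\Psi(f)=f-l$ and $a=\tau=0$. They give
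\[
\int_{B_{1/2}}\big(\cE+|\nabla(f-l)|^2_\Theta\big)\leq C\int_{B_1}(f-l)^2 .
\]
By \eqref{asym} and Lemma \ref{cs}, as $\rho\to\infty$ the coefficients subconverge in the interior to those of \eqref{lin}. So the compactness argument of Lemma \ref{decay} applies. For every large $\rho$ it gives $\theta\in[\theta_0,\frac12]$ with $\mathfrak b(\theta\rho)\leq\theta^{-\gamma}\mathfrak b(\rho)$. Iterating from a scale $R$ down to a fixed large $\rho$ gives $\mathfrak b(\rho)\leq C_\rho R^{\gamma}R^{-2\gamma}$. Letting $R\to\infty$, we conclude that $f$ is affine.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Only the volume growth and the number of parameters remain. The geodesic ball of radius $R$ about a fixed point of the torus is comparable to the preimage of $B(o,R)$. Its volume is therefore $\approx R^{n-2}\cdot R^4$. By \eqref{asym}, $A=\lim_{t\to\infty}D^2u(x+te)$. So different admissible forms give different toric metrics.
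\end{proof}

\section{Examples}\label{examples}

The only hypotheses of Theorem \ref{precise} concern the normals, so they are easy to check. We give two families in which the canonical bundle is in general not trivial, so that the metrics are not Ricci-flat.

\begin{exa}
Let $n=3$. An admissible form is $A=\ip{\nu}{\cdot}^2$, where the plane $\ip{\nu}{x}=0$ contains a vector on which all the $\nu_a$ are positive, and $\det(\nu,\nu_a,\nu_b)\neq0$ for all $a\neq b$. Blow up $\bbC^3$ along one coordinate axis, and then along the proper transform of another. The normals are
\[
(1,0,0),\quad(0,1,0),\quad(0,0,1),\quad(1,1,0),\quad(0,1,1).
\]
Every generic $\nu$ with entries of both signs is admissible. So each K\"ahler class contains a three-parameter family of complete scalar-flat metrics with volume growth $R^5$. Both exceptional divisors are non-compact.
\end{exa}

\begin{exa}
Let $M$ be a projective toric manifold and $L$ an ample line bundle on it. The total space of $L^{-1}$ is strictly unbounded, since its polyhedron contains a translate of the cone over the polytope of $L$. Hence it carries complete scalar-flat K\"ahler metrics in every K\"ahler class. The momentum construction \cite{hs} needs a metric of constant scalar curvature on the base. Here $M$ is arbitrary. For instance it may be the blow-up of $\bbC\mathbb P^2$ at a point, which has no K\"ahler metric of constant scalar curvature.
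\end{exa}

\begin{thebibliography}{99}

\bibitem{a1} M. Abreu, \emph{K\"ahler geometry of toric varieties and extremal metrics}, Internat. J. Math. 9 (1998), 641--651.

\bibitem{as} M. Abreu and R. Sena-Dias, \emph{Scalar-flat K\"ahler metrics on non-compact symplectic toric 4-manifolds}, Ann. Global Anal. Geom. 41 (2012), 209--239.

\bibitem{ac} V. Apostolov and C. Cifarelli, \emph{Hamiltonian 2-forms and new explicit Calabi--Yau metrics and gradient steady K\"ahler--Ricci solitons on $\bbC^n$}, arXiv:2305.15626.

\bibitem{alp} V. Apostolov, A. Lahdili and C.-M. Pan, \emph{From Calabi's extremal metrics to scalar-flat K\"ahler cones}, arXiv:2603.29911.

\bibitem{ar} V. Apostolov and Y. Rollin, \emph{ALE scalar-flat K\"ahler metrics on non-compact weighted projective spaces}, Math. Ann. 367 (2017).

\bibitem{cs} D. Calderbank and M. Singer, \emph{Einstein metrics and complex singularities}, Invent. Math. 156 (2004), 405--443.

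\bibitem{cc} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (I): a priori estimates}, J. Amer. Math. Soc. 34 (2021), 909--936.

\bibitem{ci} C. Cifarelli, \emph{Explicit complete Ricci-flat metrics and K\"ahler--Ricci solitons on direct sum bundles}, arXiv:2410.23645.

\bibitem{cr} R. Conlon and F. Rochon, \emph{New examples of complete Calabi--Yau metrics on $\bbC^n$ for $n\geq3$}, arXiv:1705.08788.

\bibitem{d0} S. Donaldson, \emph{Scalar curvature and stability of toric varieties}, J. Differential Geom. 62 (2002), 289--349.

\bibitem{d1} S. Donaldson, \emph{Interior estimates for solutions of Abreu's equation}, Collect. Math. 56 (2005), 103--142.

\bibitem{d2} S. Donaldson, \emph{Constant scalar curvature metrics on toric surfaces}, Geom. Funct. Anal. 19 (2009), 83--136.

\bibitem{e} L. C. Evans, \emph{Quasiconvexity and partial regularity in the calculus of variations}, Arch. Rational Mech. Anal. 95 (1986), 227--252.

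\bibitem{fe} Y. Feng, \emph{Examples of toric scalar-flat K\"ahler surfaces with mixed-type ends}, arXiv:2411.01459.

\bibitem{g} V. Guillemin, \emph{Kaehler structures on toric varieties}, J. Differential Geom. 40 (1994), 285--309.

\bibitem{hs} A. Hwang and M. Singer, \emph{A momentum construction for circle-invariant K\"ahler metrics}, Trans. Amer. Math. Soc. 354 (2002), 2285--2325.

\bibitem{j} D. Joyce, \emph{Explicit construction of self-dual 4-manifolds}, Duke Math. J. 77 (1995), 519--552.

\bibitem{li2} Y. Li, \emph{A new complete Calabi--Yau metric on $\bbC^3$}, Invent. Math. 217 (2019), 1--34.

\bibitem{li} Y. Li, \emph{SYZ geometry for Calabi--Yau 3-folds: Taub-NUT and Ooguri--Vafa type metrics}, arXiv:1902.08770.

\bibitem{ma} T. Ma, \emph{New Calabi--Yau metrics of Taub-NUT type on $\bbC^{N+1}$}, arXiv:2601.06756.

\bibitem{min} D. Min, \emph{Construction of higher-dimensional ALF Calabi--Yau metrics}, arXiv:2306.01866.

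\bibitem{s1} R. Sena-Dias, \emph{Curvature of scalar-flat K\"ahler metrics on non-compact symplectic toric 4-manifolds}, Differential Geom. Appl. 33 (2014), 149--182.

\bibitem{s2} R. Sena-Dias, \emph{Uniqueness among scalar-flat K\"ahler metrics on non-compact toric 4-manifolds}, arXiv:1908.09789.

\bibitem{si} S. Simanca, \emph{K\"ahler metrics of constant scalar curvature on bundles over $\bbC P_{n-1}$}, Math. Ann. 291 (1991), 239--246.

\bibitem{sz} G. Sz\'ekelyhidi, \emph{Degenerations of $\bbC^n$ and Calabi--Yau metrics}, arXiv:1706.00357.

\bibitem{tw} N. Trudinger and X.-J. Wang, \emph{The Bernstein problem for affine maximal hypersurfaces}, Invent. Math. 140 (2000), 399--422.

\bibitem{vc} C. van Coevering, \emph{Ricci-flat K\"ahler metrics on crepant resolutions of K\"ahler cones}, Math. Ann. 347 (2010), 581--611.

\bibitem{wa} Y. Wang, \emph{On the $C^{2,\alpha}$ regularity of the complex Monge--Amp\`ere equations}, Math. Res. Lett. 19 (2012), 939--946.

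\bibitem{we} B. Weber, \emph{A classification of scalar-flat toric K\"ahler instantons in dimension 4}, arXiv:2104.00892.

\bibitem{y} Q. Yao, \emph{Uniqueness of scalar-flat ALE K\"ahler metrics}, arXiv:2611.03736.

\end{thebibliography}

\end{document}
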